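\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\sE}{\mathsf E}
\newcommand{\bJ}{\mathbf J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Long Time Behavior and Transition to Chaos\\ for Randomly Interacting Particle Systems}
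\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A system of $N$ diffusing particles coupled through independent Gaussian weights of variance $g^2/N$ is considered. This is the random neural network of Sompolinsky, Crisanti and Sommers, with additive noise of intensity $\sigma>0$. Its mean field limit on bounded time intervals is well understood. We study the opposite order of limits, in which time goes to infinity first. For all $g$ and $\sigma$ we show that the stationary state is asymptotically described by Gaussian solutions of the mean field equation and has no frozen component. We then bound the top Lyapunov exponent of the $N$-particle system from below by a mean field exponent. As a consequence, we establish the predicted transition to chaos in the presence of small noise: for almost every realization of the weights and all large $N$, the exponent is negative if $g<1$ and positive if $g>1$, with bounds that depend on neither $N$ nor the noise intensity.

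\medskip\noindent{\bf AMS subject classifications:} 60K35; 37H15; 60F10; 82C32.

\noindent{\bf Keywords:} Mean field interaction, interacting diffusions, random neural networks, stationary distributions, Lyapunov exponents, relative entropy.
\end{abstract}

\section{Introduction}

For $N\ge1$, let $X^1,\dots,X^N$ be real valued processes, representing the states of $N$ particles (neurons), that solve
\begin{equation}\label{model}
dX^i_t=\Big(-X^i_t+\sum_{j=1}^NJ_{ij}\phi(X^j_t)\Big)dt+\sigma\,dW^i_t,\qquad \phi=\tanh .
\end{equation}
Here the $W^i$ are independent Brownian motions (BM), and the weights $J_{ij}$ are independent $N(0,g^2/N)$ variables, drawn once and then held fixed. In classical weakly interacting systems the weights are of order $1/N$, and sums normalized by $N^{-1/2}$ describe the fluctuations about the law of large numbers. Their Gaussian limits were found by Sznitman \cite{Sz} and Shiga and Tanaka \cite{ST}. Budhiraja and Wu \cite{BW}, motivated in part by the neuronal models of \cite{FTC}, obtained the joint limits for several populations and in the presence of a common factor. In \eqref{model} sums on this fluctuation scale drive the dynamics themselves.

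The system with $\sigma=0$ was introduced by Sompolinsky, Crisanti and Sommers \cite{SCS}. They predicted that in the steady state each particle is a Gaussian process with a self-consistent covariance, and that the top Lyapunov exponent becomes positive when $g$ exceeds $1$. The predictions were extended to noisy networks in \cite{MSS,SGH}; see \cite{CS} for a detailed account and \cite{EWA} for simulations. On the rigorous side, the mean field limit on a fixed time interval follows from the large deviation analysis of Ben Arous and Guionnet \cite{BG,Gu}, adapted to neural networks in \cite{MS,CT}. Its universality is studied in \cite{DLZ,To}. Equilibria of this and related systems are counted in \cite{WT,BFK}.

These results do not determine the stationary distribution or the Lyapunov exponent, for two reasons. First, the state at a very late time depends strongly on $J$. An attractor with an exponentially small basin is invisible on bounded time intervals, yet it could carry the stationary distribution. Second, by subadditivity, the norm of the linearized flow at a finite time bounds the exponent only from above. Lower bounds are known for few dissipative equations; see \cite{BBP}. We are not aware of an earlier proof that \eqref{model} has a positive exponent for any value of the parameters.

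The goal of this work is to resolve these two difficulties for $\sigma>0$. Theorem \ref{thm1} shows that the mean field equation describes the long run behavior from every initial state of bounded norm, even one chosen with knowledge of $J$. There is no restriction on $g$. Theorem \ref{thm2} bounds the Lyapunov exponent from below by a mean field exponent, and Theorem \ref{thm3} locates the small noise transition at $g=1$. The case $\sigma=0$ and the exact value of the limiting exponent are not settled here (see Remark \ref{rem}).

The proofs rest on an entropy bound. A random initial state whose law has relative entropy $bN$ can make $J$ act in a non-Gaussian way along the resulting trajectory, but only by a total relative entropy $b$ per particle, over all time. Hence only a recurrent part of the trajectory can remain non-Gaussian. We show that this part can be reconstructed, by iterating $J$, from one noisy observation of it. The reconstruction uses up the entropy bound exactly, which forces the recurrent part to be Gaussian, and then to vanish. For the Lyapunov exponent, we show that the noise adds an independent Gaussian component to every tangent vector that is not localized, and that this component grows at the mean field rate.

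The averaged density behind the entropy bound is the one used in \cite{BG,MS}. The use of entropy to prove Gaussianity of vectors chosen after the matrix, and the passage to a limit operator, follow ideas of Backhausz and Szegedy \cite{BS1,BS2}.

Section \ref{s2} introduces the model and the mean field equation, and Section \ref{s3} states the results. The entropy bound and its consequences are in Section \ref{s4}. The three theorems are proved in Sections \ref{s5}, \ref{s6} and \ref{s7}.

We use the following notation. On $\R^N$, $\langle u,v\rangle=N^{-1}\sum_iu_iv_i$, and $\|\cdot\|$ is the corresponding norm or operator norm. Functions act on vectors coordinatewise. A kernel is a function on $\R^2$. Products, powers and the order $\le$ of kernels are pointwise, while $K\succeq0$ means that $K$ is nonnegative definite. By Schur's theorem the latter property is preserved by products. We write $\gamma_C$ for the centered Gaussian law with covariance $C$, $\gamma$ for the standard one in any dimension, and $\phi_a=\phi*\gamma_a$. Relative entropy is denoted by $\Ent(\cdot|\cdot)$, and $d_{BL}$ is the bounded-Lipschitz metric for laws on $C([0,\infty))$. Positive constants $\kappa,\kappa_1,\dots$ may change from one estimate to another.

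\section{Model}\label{s2}

Fix $g,\sigma>0$. The matrices $J=J_N$ are defined on one probability space. The symbols $\PP_x,\E_x$ refer to the BM only, with $J$ fixed and $X_0=x$. With $O_t=\sigma\int_0^te^{-(t-s)}dW_s$,
\begin{equation}\label{mild}
X_t=e^{-t}x+\int_0^te^{-(t-s)}J\phi(X_s)\,ds+O_t,\qquad \|X_t\|\le e^{-t}\|x\|+\|J\|+\|O_t\|.
\end{equation}
By Gaussian concentration, for each $T$ and all large $N$,
\begin{equation}\label{OU}
\PP\big(\sup\nolimits_{t\le T}\|O_t\|>2\sigma\big)\le e^{-N}.
\end{equation}
The diffusion is nondegenerate and positive recurrent; let $\pi_N$ be its stationary distribution. The derivative $U_t=M_tu$ of $X_t$ with respect to $x$ in the direction $u$, the noise being held fixed, solves
\begin{equation}\label{tangent}
\dot U_t=-U_t+JD_tU_t,\qquad D_t=\operatorname{diag}\phi'(X_t),\qquad U_0=u.
\end{equation}
By the subadditive ergodic theorem, the top Lyapunov exponent
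\begin{equation}\label{lyap}
\lambda_N=\lim_{t\to\infty}t^{-1}\log\|M_t\|=\inf_{T>0}T^{-1}\E_{\pi_N}\log\|M_T\|
\end{equation}
exists almost surely and depends only on $J$ and $\sigma$.

Let $e_s(t)=e^{-(t-s)}1_{\{t\ge s\}}$, and for a kernel $C$ let $\cG C=\iint C(r,r')\,e_r\otimes e_{r'}\,dr\,dr'$.

\begin{definition}
Denote by $\cD$ the set of bounded continuous kernels $\Delta\succeq0$ that solve the mean field equation
\begin{equation}\label{dmft}
\Delta=\cG C+\sigma^2\int_\R e_s\otimes e_s\,ds,\qquad C(t,t')=g^2\,\E[\phi(\xi_t)\phi(\xi_{t'})],
\end{equation}
where $\xi$ is the centered Gaussian process with covariance $\Delta$. Denote by $\cM$ the set of laws of $(\xi_t)_{t\ge0}$ for $\Delta\in\cD$.
\end{definition}

In words, $\xi$ solves $d\xi=(-\xi+G)dt+\sigma dW$ on $\R$, where $G$ is an independent Gaussian process with the covariance of $g\phi(\xi)$.

\section{Long time behavior of the particle system}\label{s3}

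\subsection{Some integral operators}

Call a kernel $V$ \emph{admissible} if it is continuous, $V\succeq0$ and $0\le V\le g^2$. The operator $\cT_VK=\cG(VK)$ then preserves both orders. Define
\[
K^V_s=\sum_{n\ge0}\cT_V^n(e_s\otimes e_s),\qquad R^V(s,t)=K^V_s(t,t).
\]
The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lin}
Let $V$ be admissible.

$(a)$ For $s\le r\le t$ we have $K^V_s\ge R^V(s,r)K^V_r$, and so $R^V(s,t)\ge R^V(s,r)R^V(r,t)$. Also $e^{-2(t-s)}\le R^V(s,t)\le e^{2(g-1)(t-s)}$.

$(b)$ Let $\varsigma\ge0$, and let $\Gamma\succeq0$ be bounded and continuous with $\Gamma=\cT_V\Gamma+\varsigma^2\int e_s\otimes e_s\,ds$. Then, with $\kappa$ depending only on $g$,
\begin{equation}\label{haag}
\Gamma(t,t)\le\varsigma^2\int_s^tR^V(r,t)\,dr+\kappa(1+t-s)R^V(s,t)\Gamma(s,s),\qquad s\le t.
\end{equation}
If $\varsigma>0$, then $\Gamma=\varsigma^2\int K^V_s\,ds$.
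\end{lemma}

For $\Delta\in\cD$ let $V_\Delta(t,t')=g^2\E[\phi'(\xi_t)\phi'(\xi_{t'})]$. On $(0,\infty)^2$ the kernel $K_0^{V_\Delta}$ solves $(\partial_t+1)(\partial_{t'}+1)K=V_\Delta K$, which is the equation from which the exponent is predicted in \cite{SCS,SGH}. Define the mean field exponent
\[
\Lambda(g,\sigma)=\sup_{T>0}\ \inf_{\Delta\in\cD}\ \frac1{2T}\log R^{V_\Delta}(0,T).
\]
Since $\Delta(t,t)\le g^2+\sigma^2/2$, the kernels $V_\Delta$ have a common positive lower bound, and so $\Lambda>-1$.

\subsection{Main results}

All three theorems hold for almost every sequence $(J_N)$. Let $\mu^N_t=N^{-1}\sum_i\delta_{X^i_{t+\cdot}}$ be the empirical measure of the trajectories after time $t$.

\begin{theorem}\label{thm1}
For all $g,\sigma>0$ and $M<\infty$,
\[
\lim_{T\to\infty}\limsup_{N\to\infty}\ \sup_{\|x\|\le M,\ \|y\|\le1}\ \frac1T\int_0^T\E_x\Big[d_{BL}(\mu^N_t,\cM)+|\langle y,\phi(X_t)\rangle|\Big]dt=0 .
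\]
In particular, $\E_{\pi_N}d_{BL}(\mu^N_0,\cM)\to0$ and $N^{-1}\sum_i\big(\int\phi(x_i)\,\pi_N(dx)\big)^2\to0$.
\end{theorem}

\begin{theorem}\label{thm2}
For all $g,\sigma>0$, $\liminf_{N\to\infty}\lambda_N\ge\Lambda(g,\sigma)$.
\end{theorem}

\begin{theorem}\label{thm3}
$(a)$ For every $g_1>1$ there is $c>0$ such that, for every $g\ge g_1$,
\[
\inf_{0<\sigma\le cg}\ \liminf_{N\to\infty}\lambda_N>0 .
\]
$(b)$ For $g<1$, $\lim_{\sigma\downarrow0}\limsup_{N\to\infty}|\lambda_N-(g-1)|=0$.
\end{theorem}

\begin{remark}\label{rem}
(i) The last statement of Theorem \ref{thm1} says that there is no spin glass order at any positive temperature. By Theorem \ref{thm3}$(a)$, the system is chaotic at every noise intensity once $g$ is large enough.

(ii) We do not prove that $\cD$ consists only of the stationary solution studied in \cite{SGH}, and we do not prove a matching upper bound in Theorem \ref{thm2}. The limit $N\to\infty$ is always taken at fixed $\sigma>0$.
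\end{remark}

\section{An entropy bound and its consequences}\label{s4}

\subsection{Limit spaces}

Uniform estimates will be proved by contradiction along a sequence $N=N_k\to\infty$. Fix such a sequence and a free ultrafilter; limits in $k$ are taken along it. We use the following standard facts (see \cite{ES,He}).

Let $\Omega$ be the ultraproduct of the sets $\{1,\dots,N\}$ with their uniform measures, with expectation $\sE$, and write $L^2=L^2(\Omega)$. A sequence $v$ of vectors with bounded norms has a pointwise limit $v^\circ\in L^2$. Joint laws of such limits are the weak limits of the joint empirical measures. Let $\HH$ be the Hilbert space of bounded sequences modulo null sequences. Then $L^2$ is a closed subspace of $\HH$, which contains the sequences with uniformly bounded entries, and $v\mapsto v^\circ$ is the orthogonal projection onto it. The orthogonal complement consists of the classes of sequences supported on $o(N)$ sites. We call these \emph{singular}.

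\begin{lemma}\label{Jfacts}
Almost surely, $\limsup_N\|J^n\|\le(n+1)g^n$ for all $n\ge1$. Moreover, in every limit space, $\langle v,J^nw\rangle=0$ and $\|Jw\|=g\|w\|$ for all singular $v,w$ and $n\ge1$.
\end{lemma}

\begin{proof}
The first statement is proved in \cite{BY}. For fixed unit vectors, the means of $\langle v,J^nw\rangle$ and $\|Jw\|-g$ tend to $0$ uniformly, since the mean of $J^n$ is $o(1)$ times the identity. On $\{\|J\|\le3g\}$ both are $O(N^{-1/2})$-Lipschitz functions of the standardized entries. So on this event they exceed $\varepsilon$ in absolute value with probability at most $e^{-\kappa N}$. Unit vectors supported on $\theta N$ sites have an $\varepsilon$-net of size $e^{\kappa N/4}$ when $\theta$ is small. A union bound and the Borel--Cantelli lemma finish the proof.
\end{proof}

From now on $\|J\|\le3g$. Then $J$ acts on $\HH$, and $\bJ v=(Jv)^\circ$ defines a bounded operator on $L^2$.

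\subsection{Programs and generic noise}

A \emph{program} is a finite list of bounded Lipschitz functions $f_1,\dots,f_n$. From input vectors $\xi=(\xi_1,\dots,\xi_p)$ it produces \emph{queries} $v_l$ and \emph{answers} $h_l$ by
\[
v_l=f_l(\xi,h_1,\dots,h_{l-1}),\qquad h_l=Jv_l,\qquad l=1,\dots,n.
\]
Their limits in $L^2$ satisfy the same relations with $\bJ$ in place of $J$. By locally uniform approximation of the $f_l$, there is a countable family $\mathcal P$ that approximates every program, uniformly in $N$ and over inputs of bounded norm.

The \emph{closure} of a countable subset of $L^2$ is the $\sigma$-field $\cA$ generated by it and by the answers of all programs with inputs from it. The space $L^2(\cA)$ is separable, the queries are dense in it, and $\bJ$ maps it into itself.

A \emph{noise} $Z$ consists of $N$ independent copies of a centered Gaussian sequence, or is the process $O$. In the second case its coordinates are the vectors $O_t$ with $t$ rational. Let $s$ be a countable family of bounded sequences of vectors, called \emph{seeds}; these may depend on $J$.

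\begin{definition}
A sequence of realizations of $Z$ is \emph{generic over $s$} if the following hold.

(i) Each coordinate has bounded norm, and the empirical measure of $Z$ converges to the law of one copy.

(ii) Consider any program whose inputs are seeds, coordinates of $Z$, and vectors $Jw$ with $w$ singular. Then $\langle1,v_n\rangle$ has the same limit as its expectation over the noise, the other inputs being held fixed.
\end{definition}

In (ii) the vectors $w$ may be chosen after the realization.

\begin{lemma}\label{generic}
Every sequence of events of probability at least $e^{-o(N)}$ contains a generic sequence of realizations.
\end{lemma}

\begin{proof}
Fix a program in $\mathcal P$ and $\varepsilon>0$. By Gaussian concentration, $\langle1,v_n\rangle$ is within $\varepsilon$ of its mean outside an event of probability $2e^{-\kappa N}$, where $\kappa$ does not depend on the other inputs. By a net argument the same holds, with $2\varepsilon$ and $\kappa/2$, simultaneously for all $w$ of norm at most $1/\varepsilon$ supported on $\theta N$ sites, if $\theta$ is small. By the theorems of Cram\'er and Sanov, (i) also amounts to countably many requirements, each of which fails with exponentially small probability. A diagonal argument concludes.
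\end{proof}

If $O$ is generic over $x$, then $t\mapsto\phi(X_t)$ is asymptotically equicontinuous in norm. The limit of \eqref{mild}, still denoted by $X$, is therefore the unique solution in $L^2$ of
\begin{equation}\label{limX}
X_t=e^{-t}x^\circ+\int_0^te^{-(t-s)}\bJ\phi(X_s)\,ds+O_t .
\end{equation}
By Picard iteration and Riemann sums it is a limit of linear combinations of inputs and answers of programs. So it is measurable for the closure of $(x^\circ,O)$, and its joint law with the seeds and with the outputs of programs applied to it is the same for all generic realizations. By Lemma \ref{generic}, the corresponding empirical measures converge in probability to this law.

\subsection{The entropy bound}

For a program and a law $\mathsf m$ on $\R^{p+n}$, let $C(\mathsf m)=g^2(\int f_lf_{l'}\,d\mathsf m)_{l,l'}$.

\begin{lemma}\label{volume}
Almost surely the following holds for every program in $\mathcal P$, every $\mathsf m$, and every $b<\Ent(\mathsf m|\gamma\otimes\gamma_{C(\mathsf m)})$. There is a neighborhood $\mathcal U$ of $\mathsf m$ such that, for all large $N$,
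\[
\gamma\big\{\xi\in\R^{Np}:\text{ the empirical measure of }(\xi,h)\text{ is in }\mathcal U\big\}\le e^{-bN}.
\]
\end{lemma}

\begin{proof}
Let $\xi$ have law $\gamma$ and be independent of $J$. Perturb the program by setting $h_l=Jv_l+\delta\zeta_l$, with independent standard normal vectors $\zeta_l$. Given $(J,\xi)$, the density of $h$ is $\prod_{l,i}\gamma_{\delta^2}(h_{l,i}-(Jv_l)_i)$, where the $v_l$ are fixed functions of $(\xi,h)$. Integrating over the rows of $J$ shows that the density of $h$ given $\xi$ is
\[
\prod_{i=1}^N\gamma_{C(\mathsf m_N)+\delta^2I}(h_{1,i},\dots,h_{n,i}),
\]
where $\mathsf m_N$ is the empirical measure of $(\xi,h)$.

If $\delta^2I\preceq\Sigma\preceq\Sigma'\preceq\Sigma+\delta^3I$, then $\gamma_\Sigma\le(1+\delta)^{n/2}\gamma_{\Sigma'}$. As $C(\mathsf m_N)$ is bounded, finitely many matrices $\Sigma'$ suffice to dominate all the densities that occur. Sanov's theorem now gives
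\[
\limsup_N\frac1N\log P\big(d_{BL}(\mathsf m_N,\mathsf m)\le\kappa\delta\big)\le\frac{n\delta}2-\inf\Ent(\mathsf m'|\gamma\otimes\gamma_{\Sigma'}),
\]
where $P$ averages over $(J,\xi,\zeta)$ and the infimum is over $\mathsf m',\Sigma'$ within $O(\delta)$ of $\mathsf m,C(\mathsf m)$. By joint lower semicontinuity of relative entropy, the right side is less than $-b$ for small $\delta$.

If $\|J\|\le3g$ and all $\|\zeta_l\|\le2$, the perturbation moves $\mathsf m_N$ by $O(\delta)$. The condition on $\zeta$ is independent of $(J,\xi)$ and has probability tending to one. So the bound holds for the original program on $\{\|J\|\le3g\}$, with the ball of radius $\delta$. Apply Markov's inequality and the Borel--Cantelli lemma, using a countable base of neighborhoods and rational values of $b$.
\end{proof}

We fix from now on a sequence $(J_N)$ for which Lemmas \ref{Jfacts} and \ref{volume} hold. Two families of inputs $\xi=(\xi_j)_{j\ge1}$ will be used.

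\begin{itemize}
\item[(A)] $\xi_j=s_j+Z_j$, where $s_j\in L^2$, only finitely many $s_j$ are nonzero, and $Z$ is a standard normal noise, generic over $s$. Put $b=\frac12\sum_j\sE s_j^2$.
\item[(B)] $\xi_1=X_1$, and $\xi_2,\xi_3,\dots$ are obtained by orthonormalizing the variables $O_t-e^{1-t}O_1$, $t>1$ rational. Here $O$ is generic over $x$.
\end{itemize}

In case (A) the law of $\xi$ at level $N$ has relative entropy $(b+o(1))N$ with respect to $\gamma$. In case (B) it has relative entropy at most $bN$ for some finite $b$, by Girsanov's theorem and \eqref{mild}.

\begin{lemma}\label{entropy}
In either case let $\cA$ be the closure of $\xi$.

$(a)$ For all $p$ and $v_1,\dots,v_n\in L^2(\cA)$, with $C=g^2(\sE v_lv_{l'})_{l,l'}$,
\[
\Ent\big(\mathrm{Law}(\xi_1,\dots,\xi_p,\bJ v_1,\dots,\bJ v_n)\,\big|\,\gamma\otimes\gamma_C\big)\le b.
\]

$(b)$ For $(\alpha,v)\in\ell^2\oplus L^2(\cA)$ put $I(\alpha,v)=\sum_j\alpha_j\xi_j+g^{-1}\bJ v$. Suppose that $z^a_1,\dots,z^a_n$ tend weakly to $0$ in $\ell^2\oplus L^2(\cA)$ as $a\to\infty$, and that their Gram matrix tends to $C$. Then, for every random vector $\Theta$ on $\Omega$, the law of $(\Theta,I(z^a_1),\dots,I(z^a_n))$ tends to $\mathrm{Law}(\Theta)\otimes\gamma_C$.
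\end{lemma}

\begin{proof}
$(a)$ First let the $v_l$ be the queries of a program in $\mathcal P$, and let $\mathsf m$ be the law in question. Under the law $Q$ of $\xi$ at level $N$, the set $A$ in Lemma \ref{volume} has probability tending to one. The claim follows from
\begin{equation}\label{entineq}
Q(A)\log(1/P(A))\le\Ent(Q|P)+\log2
\end{equation}
with $P=\gamma$. The general case follows by taking marginals, by density of the queries, and by lower semicontinuity.

$(b)$ By $(a)$, the joint law of the values of $I$ on an orthonormal basis is absolutely continuous with respect to $\gamma$. Hence, for bounded continuous $f$ and $F$, we have $\sE[F(\Theta)f(I(z^a))]=\int\rho\,f(\hat z^a)\,d\gamma$, where $\rho\in L^1(\gamma)$ is fixed and $z\mapsto\hat z$ is the canonical isonormal process. Approximating $\rho$ by functions of finitely many coordinates shows that the limit is $\int\rho\,d\gamma\int f\,d\gamma_C$.
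\end{proof}

\subsection{The action of $J$ on fluctuations}

The next result places no restriction on the seeds.

\begin{proposition}\label{fresh}
Let $Z$ be generic over $s$. Let $\cS$ be the closure of $s^\circ$ together with countably many variables $(Jw)^\circ$, $w$ singular, and let $\cA$ be the closure of these variables and $Z$. Then
\[
\big\{\bJ v:\ v\in L^2(\cA),\ \sE[v|\cS]=0\big\}
\]
is a centered Gaussian family with covariance $g^2\sE[vv']$. This family, $Z$ and $\cS$ are mutually independent.
\end{proposition}

\begin{proof}
Count the vectors $Jw$ among the seeds. The statement concerns only joint laws of outputs of programs, so we may choose any generic realization, and we may assume that $Z$ is standard normal. Take copies $Z^1,Z^2,\dots$ of the noise and a further standard normal noise $\zeta$, jointly generic over the seeds.

Fix a program. For rational $\delta\ge0$ let $v^{a,\delta}$ be its vector of queries when the inputs are $(s+\delta\zeta,Z^a)$. By genericity, the sequence indexed by $a$ that lists $Z^a$, all $v^{a,\delta}$ and $\bJ v^{a,\delta}$, and a set of generators of $\cS$, is exchangeable. By de Finetti's theorem it is i.i.d.\ given its tail $\sigma$-field $\mathcal I\supset\cS$. Thus $v^{a,\delta}$ converges weakly to $\bar v^\delta=\sE[v^{1,\delta}|\mathcal I]$, and $\bJ\bar v^\delta$ is $\mathcal I$-measurable.

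For $\delta>0$, the finitely many inputs $s/\delta+\zeta$ that are used, together with $Z^1,Z^2,\dots$, form a family of type (A). By Lemma \ref{entropy}$(b)$, the pair $(Z^a,\bJ(v^{a,\delta}-\bar v^\delta))$ is asymptotically independent of $\mathcal I$, with independent Gaussian components and the stated covariance. Its conditional law given $\mathcal I$ does not depend on $a$, so this holds exactly for $a=1$. By continuity in $L^2$ it also holds for $\delta=0$.

It follows that $\bar v^0_l$ is a Gaussian average of $f_l$, hence a deterministic function of $s$ and of $\bJ\bar v^0_1,\dots,\bJ\bar v^0_{l-1}$. By induction on $l$ it is $\cS$-measurable, so it equals $\sE[v^{1,0}_l|\cS]$. Density of the queries completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s5}

The main step is the following statement about the limit equation.

\begin{proposition}\label{cesaro}
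Let $O$ be generic over $x$, and let $X$ solve \eqref{limX}. For every $y\in L^2$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\Big(d_{BL}\big(\mathrm{Law}(X_{t+\cdot}),\cM\big)+|\sE[y\phi(X_t)]|\Big)dt=0 .
\]
\end{proposition}

We first fix some notation. Let $(x_t)_{t\in\R}$ be a continuous curve in $L^2$ and $\Gamma$ a continuous covariance kernel. Let $(\eta,\eta')$ be centered Gaussian with variances $\Gamma(t,t),\Gamma(t',t')$ and covariance $c$. By Mehler's formula,
\begin{equation}\label{mehler}
F_{t,t'}(c):=g^2\,\sE\Cov_{\eta,\eta'}\big(\phi(x_t+\eta),\phi(x_{t'}+\eta')\big)=\sum_{n\ge1}A_n(t,t')c^n,
\end{equation}
where $A_n(t,t')=\frac{g^2}{n!}\sE\big[\phi^{(n)}_{\Gamma(t,t)}(x_t)\phi^{(n)}_{\Gamma(t',t')}(x_{t'})\big]$. Thus $A_n\succeq0$. Also $0\le F'_{t,t'}\le g^2$, because $0\le\phi'\le1$. For $K\succeq0$ with $K(t,t)\le\Gamma(t,t)$, put
\[
\cN(K)=\sum_{n\ge1}A_nK^n,\qquad B(K)=\sum_{n\ge1}A_nK^{n-1}.
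\]
Then $\cN(K)=B(K)K$, the map $\cN$ is monotone for both orders, and $B$ is monotone for $\preceq$. If $K$ is continuous, $B(K)$ is admissible.

\subsection{Limit points of the trajectory}

Let $\cA$ be the closure of the family (B), so that $X_t$ is $\cA$-measurable for $t\ge1$. The curve $t\mapsto\phi(X_{t\vee1})$ is bounded and uniformly continuous in $L^2(\cA)$. Consider the time translates of the pair formed by this curve and its Gram kernel. They are relatively compact for the metrizable topology of locally uniform convergence, with the weak topology on the unit ball of $L^2(\cA)$.

Suppose that the translates by $t_a\to\infty$ converge. Let $m_t$ be the weak limit of $\phi(X_{t_a+t})$, and let $C/g^2$ be the limit of the Gram kernel of $\phi(X_{t_a+t})-m_t$. Put $x_t=\bJ\int e_s(t)m_s\,ds$. By \eqref{limX} and Lemma \ref{entropy}$(b)$, the process $X_{t_a+t}-x_t$ is asymptotically centered Gaussian and independent of $\cA$, with covariance $\Gamma=\cG C+\sigma^2\int e_s\otimes e_s\,ds$. Computing $m$ and $C$ from this description gives
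\begin{equation}\label{tap}
\dot x_t=-x_t+\bJ m_t,\qquad m_t=\phi_{\Gamma(t,t)}(x_t),\qquad\Gamma=\cG\cN(\Gamma)+\sigma^2\int e_s\otimes e_s\,ds .
\end{equation}
If $m=0$, then $\Gamma\in\cD$, and the laws of $X_{t_a+\cdot}$, which are tight, converge to an element of $\cM$.

Let $\nu$ be a limit point, as $T\to\infty$, of the law of the translate by a uniform time in $[0,T]$. It is shift invariant and is carried by the limit points just described. To prove Proposition \ref{cesaro} it suffices to show that $m=0$, $\nu$-a.s.

Write $B=B(\Gamma)$ and $P=\sigma^2\int_{-1}^0K^B_s\,ds$. Lemma \ref{lin}$(b)$ gives $\Gamma=\sigma^2\int K^B_s\,ds\succeq P$. By shift invariance,
\[
\int d\nu\int_0^\infty R^B(0,t)\,dt=\int d\nu\int_{-\infty}^0R^B(s,0)\,ds\le\frac{g^2}{\sigma^2}+\frac12 .
\]
So $P(t,t)$ is a.s.\ integrable on $[0,\infty)$. Since $P(t+r,t+r)\ge e^{-2r}P(t,t)$,
\begin{equation}\label{decay}
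P(t,t)\to0\quad\text{as }t\to\infty,\qquad\nu\text{-a.s.}
\end{equation}

As $L^2(\cA)$ is separable, its weak and norm topologies have the same Borel sets. Hence $m$ is a stationary random element of the Polish space $C(\R;L^2(\cA))$, with the norm topology on $L^2(\cA)$. By Poincar\'e's recurrence theorem there are, $\nu$-a.s., times $\tau_n\to\infty$ with
\begin{equation}\label{recur}
x_{\tau_n+t}\to x_t\quad\text{in }L^2\text{ for every }t.
\end{equation}
Fix a limit point that satisfies \eqref{decay} and \eqref{recur}.

\subsection{Reconstruction from one noisy observation}

Let $\delta^2=\sigma^2(1-e^{-2})/2$. Let $Z$ be a one-dimensional standard normal noise, generic over a dense countable subset of $L^2(\cA)$.

\begin{lemma}\label{recon}
Every $x_t$ is measurable with respect to the closure $\cA'$ of the single variable $x_0+\delta Z$.
\end{lemma}

\begin{proof}
Starting from zero, define two sequences of kernels by
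\[
K_{j+1}=\cG\cN(K_j)+\delta^2e_0\otimes e_0,\qquad \tilde K_{j+1}=\cG\cN(\tilde K_j)+\sigma^2\int_{-1}^0e_s\otimes e_s\,ds .
\]
If $0\preceq\tilde K_j\preceq P$, then $\cN(\tilde K_j)\preceq BP$, and so $\tilde K_{j+1}\preceq P$. By pointwise monotonicity and the choice of $\delta$, the kernels $K_j\succeq0$ increase pointwise and satisfy $0\le K_j\le\tilde K_j$. Their limit $K\succeq0$ is supported on $[0,\infty)^2$ and satisfies
\[
K=\cG\cN(K)+\delta^2e_0\otimes e_0,\qquad K(t,t)\le P(t,t)\le\Gamma(t,t).
\]

Let $\psi_t=\phi_{\Gamma(t,t)-K(t,t)}$, and solve in $L^2(\cA')$
\[
\dot y_t=-y_t+\bJ\psi_t(y_t),\qquad y_0=x_0+\delta Z .
\]
Apply Proposition \ref{fresh} with $\cS=\cA$. It gives $y_t=\bar y_t+\eta_t$, where $\bar y$ is $\cA$-measurable and $\eta$ is a centered Gaussian process independent of $\cA$. With $\hat K$ the covariance of $\eta$,
\[
\dot{\bar y}_t=-\bar y_t+\bJ\,\sE[\psi_t(\bar y_t+\eta_t)|\cA],\qquad\bar y_0=x_0,\qquad\hat K=\cG\hat C+\delta^2e_0\otimes e_0,
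\]
where $\hat C(t,t')=g^2\sE\Cov(\psi_t(\bar y_t+\eta_t),\psi_{t'}(\bar y_{t'}+\eta_{t'})|\cA)$ for $t,t'\ge0$.

This is a closed Volterra system for $(\bar y,\hat K)$. Since $\psi_t$ has two uniformly bounded derivatives, the Gaussian averages in it are Lipschitz in the means and in the covariances. By Gronwall's lemma the solution is unique. By \eqref{mehler} and \eqref{tap}, the pair $(x,K)$ is a solution. Therefore $\sE(y_t-x_t)^2=K(t,t)$, which tends to $0$ by \eqref{decay}. Now \eqref{recur} gives $y_{\tau_n+t}\to x_t$ in $L^2$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm1}}

By Lemma \ref{recon} and \eqref{tap}, $v_t=\int e_s(t)m_s\,ds$ belongs to $L^2(\cA')$, and $\bJ v_t=x_t$. Let $Q(t,t')=g^2\sE[v_tv_{t'}]$. Take a finite set $S$ of times that contains $0$. Lemma \ref{entropy}$(a)$, for the input $x_0/\delta+Z$, gives
\[
\Ent\big(\mathrm{Law}(x_0/\delta+Z,\,x_S)\,\big|\,\gamma\otimes\gamma_{Q|_S}\big)\le\frac{\sE x_0^2}{2\delta^2}.
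\]
Since $Z$ is independent of $x$, the chain rule shows that the left side equals
\[
\Ent\big(\mathrm{Law}(x_S)\,\big|\,\gamma_{Q|_S}\big)+\frac{\sE x_0^2}{2\delta^2}.
\]
Thus $x$ is centered Gaussian with covariance $Q$. It follows from \eqref{tap} that $\Delta=Q+\Gamma\in\cD$.

Let $B_\Delta(\cdot)$ be the map $B(\cdot)$ built from the zero curve and the kernel $\Delta$. Since $\phi$ is odd,
\[
Q=\cG\big(B_\Delta(Q)Q\big),\qquad\Delta=\cG\big(B_\Delta(\Delta)\Delta\big)+\sigma^2\int e_s\otimes e_s\,ds .
\]
As $Q\preceq\Delta$, we have $R^{B_\Delta(Q)}(s,t)\le R^{B_\Delta(\Delta)}(s,t)$, and the latter is integrable in $s$ by Lemma \ref{lin}$(b)$. So $(1+t-s)R^{B_\Delta(Q)}(s,t)\to0$ along some sequence $s\to-\infty$. Inequality \eqref{haag} with $\varsigma=0$ gives $Q=0$. Hence $m=0$, and Proposition \ref{cesaro} is proved.

We turn to the theorem. Let $\Psi_y(x)=\E_xd_{BL}(\mu^N_0,\cM)+|\langle y,\phi(x)\rangle|$ and $\varepsilon>0$. We may assume that $e^{-1}M+3g+2\sigma\le M$. We claim that there is $T_0$ such that, for all large $N$ and all $\|x\|\le M$, $\|y\|\le1$, some integer $T(x,y)\in[1,T_0]$ satisfies
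\[
\E_x\int_0^{T(x,y)}\Psi_y(X_t)\,dt\le\varepsilon\,T(x,y).
\]
Otherwise there are $N_k\ge k$ and $x_k,y_k$ for which this fails for all integers up to $k$. In the limit space the empirical measures converge in probability, and the integrands are asymptotically equicontinuous in $t$. This contradicts Proposition \ref{cesaro}.

Now apply the claim successively, using the Markov property. By \eqref{mild} and \eqref{OU}, all restarting points in a fixed time interval have norm at most $M$ with probability tending to one. So the supremum in the theorem is at most $\varepsilon(1+T_0/T)+o(1)$. The statements about $\pi_N$ follow because $\pi_N(\|x\|>M)\to0$; for the last one take $y=\int\phi\,d\pi_N$. \qed

\section{Proof of Theorem \ref{thm2}}\label{s6}

Fix $\lambda\in(-1,\Lambda)$. Call $u\ne0$ \emph{$c$-spread} if its distance from the set of vectors supported on at most $cN$ sites is at least $c\|u\|$.

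\subsection{Growth of spread vectors}

\begin{lemma}\label{growth}
For all $c,M>0$ there are $T,\kappa>0$ such that, for all large $N$, all $\|x\|\le M$ and all $c$-spread $u$,
\[
\PP_x\Big(\max_{t\le T}e^{-\lambda t}\|U_t\|<2\|u\|\Big)\le e^{-\kappa N}.
\]
\end{lemma}

\begin{proof}
Otherwise there are $N_k\ge k$, points $x_k$ and $c$-spread unit vectors $u_k$ such that $\{\max_{t\le k}e^{-\lambda t}\|U_t\|<2\}$ has probability at least $e^{-N_k/k}$. By Lemma \ref{generic}, choose $O$ in these events, generic over $(x,u)$. Note that $u^\circ\ne0$.

\emph{Step 1: the limit equation.} Let $w_t$ be the singular part of $\int_0^tD_sU_s\,ds$. Testing against sequences with bounded entries shows that the remaining part is $\int_0^t\phi'(X_s)U_s^\circ\,ds$. Writing $U$ for $U^\circ$, we get
\[
U_t=u^\circ+(Jw_t)^\circ+\int_0^t\big(-U_s+\bJ[\phi'(X_s)U_s]\big)ds,\qquad\sE U_t^2\le4e^{2\lambda t}.
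\]
Let $\cS$ be the closure of $x^\circ$, $u^\circ$ and the $(Jw_t)^\circ$, $t$ rational. Put
\[
G_t=\bJ\big(\phi(X_t)-\sE[\phi(X_t)|\cS]\big),\qquad G'_t=\bJ\big(\phi'(X_t)U_t-\sE[\phi'(X_t)U_t|\cS]\big).
\]
By Proposition \ref{fresh}, $(G,G')$ is Gaussian, and $(G,G')$, $O$ and $\cS$ are independent. The processes $Y=X-O$ and $U$ differ from $\int_0^te_s(t)G_s\,ds$ and $\int_0^te_s(t)G'_s\,ds$ by $\cS$-measurable terms.

Let $\mathcal V$ be the closed span of $L^2(\cS)$ and all $\phi(X_s)$, $s\ge0$, and let $\Pi$ be the projection onto $\mathcal V^\perp$. Define
\[
q_t=\Pi[\phi'(X_t)U_t],\qquad U^\perp_t=\int_0^te_s(t)\bJ q_s\,ds,\qquad U^\parallel=U-U^\perp .
\]
The variable $\bJ q_t$ is the residual of $G'_t$ after projection onto the span of $G$. So $U^\perp$ is centered and independent of $(\cS,O,G)$, while $X$ and $U^\parallel$ are functions of $(\cS,O,G)$. Consequently
\[
q_t=\phi'(X_t)U_t^\perp+q^0_t,\qquad q^0_t=\Pi[\phi'(X_t)U^\parallel_t],
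\]
and the two families on the right are orthogonal. Let $K$ be the covariance of $U^\perp$ and $C^0$ the Gram kernel of $q^0$, both extended by zero to negative times. With $V(t,t')=g^2\sE[\phi'(X_t)\phi'(X_{t'})]$,
\begin{equation}\label{Keq}
K=\cT_VK+g^2\cG C^0,\qquad K(t,t)\le4e^{2\lambda t}.
\end{equation}

\emph{Step 2: the source $C^0$ does not vanish.} Since $U_0^\parallel=u^\circ$, we can fix $t_0>0$ with $U^\parallel_{t_0}\ne0$. Let $\psi_t=\phi_{\sE O_t^2}$. We claim that $\psi''_{t_0}(Y_{t_0})U^\parallel_{t_0}$ is not a constant multiple of $\psi'_{t_0}(Y_{t_0})$.

By Gaussian integration by parts, $\int_0^{t_0}e_s(t_0)\phi(X_s)ds$ has positive covariance with $O_{t_0}$, so it is not $\cS$-measurable. Hence $Y_{t_0}$ is a nondegenerate Gaussian variable given $\cS$. Also $\sE[U^\parallel_{t_0}|\cS,Y_{t_0}]=\alpha+\beta Y_{t_0}$ with $\cS$-measurable coefficients. If the claim failed with a constant $c'$, we would have $\psi_{t_0}''(z)(\alpha+\beta z)=c'\psi_{t_0}'(z)$ for all real $z$. Taking $z=0$ gives $c'=0$. As $\psi''_{t_0}$ has isolated zeros, this forces $U^\parallel_{t_0}=0$, a contradiction.

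So there is $r\in L^2$, measurable with respect to $(\cS,G)$, with $\sE[r\psi'_{t_0}(Y_{t_0})]=0$ and $\sE[r\psi''_{t_0}(Y_{t_0})U^\parallel_{t_0}]>0$. Let $\chi\ge0$ be a smooth bump function supported near $t_0$, and put
\[
p_t=\chi(t)\Big(r-\frac{\sE[r\psi'_t(Y_t)]}{\sE[\psi'_t(Y_t)]}\Big),\qquad\Theta=\frac1\sigma\int(\dot p_t+p_t)\,dW_t .
\]
Here $W$ is the BM on $\Omega$ that drives $O$, and $p$ is Lipschitz in $L^2$ and independent of $W$. Given $(\cS,G)$, the variable $\Theta$ is centered Gaussian and its covariance with $O_t$ is $p_t$. Gaussian integration by parts gives, for every $t\ge0$,
\[
\sE[\Theta\phi(X_t)]=\sE[p_t\psi'_t(Y_t)]=0,\qquad\vartheta(t):=\sE[\Theta\phi'(X_t)U^\parallel_t]=\sE[p_t\psi''_t(Y_t)U_t^\parallel].
\]
If the support of $\chi$ is small enough, $\vartheta$ is continuous, nonnegative and not identically zero. Since $\Theta\in\mathcal V^\perp$, we have $\vartheta(t)=\sE[\Theta q^0_t]$, and so $C^0\succeq\kappa\,\vartheta\otimes\vartheta$.

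\emph{Step 3: growth.} Let $t_1$ lie to the right of the support of $\chi$. Then $\cG(\vartheta\otimes\vartheta)\ge\kappa\,e_{t_1}\otimes e_{t_1}$. Iterating \eqref{Keq} in the order $\preceq$, and then using this pointwise bound, gives
\[
K(t,t)\ge\kappa\sum_{n\ge0}\cT_V^n\cG(\vartheta\otimes\vartheta)(t,t)\ge\kappa_1R^V(t_1,t).
\]
For fixed $T$, split $[t_1,t]$ into intervals of length $T$ and average over the position of the grid. Lemma \ref{lin}$(a)$ gives
\[
\log R^V(t_1,t)\ge\frac1T\int_{t_1}^{t-T}\log R^V(s,s+T)\,ds-4T .
\]
The integrand is a bounded continuous function of $\mathrm{Law}(X_{s+\cdot})$, and these laws are tight. By Proposition \ref{cesaro}, $\liminf_{t\to\infty}(2t)^{-1}\log K(t,t)\ge\Lambda>\lambda$. This contradicts \eqref{Keq}.
\end{proof}

\subsection{Escape from localized vectors}

A tangent vector may concentrate on a few sites where $\phi'(X^i)$ is very small. The next lemma shows that leaving such a state has a small exponential cost.

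\begin{lemma}\label{escape}
For all $\eta,M>0$ there are $c,T>0$ such that, for all large $N$, all $\|x\|\le M$ and all $u\ne0$,
\[
\PP_x(U_t\text{ is $c$-spread for some }t\le T)\ge e^{-\eta N}.
\]
\end{lemma}

\begin{proof}
Suppose that this fails with $c=1/k$ and $T=k$, for $N_k\ge k$, points $x_k$ and unit vectors $u_k$. Then $u$ is singular. Let $h_t=J\phi(X_t)$ and $\varepsilon>0$. We first find a time $t_0$ and sets $S$ of $o(N)$ sites such that
\begin{equation}\label{cheap}
\lim\|1_Su\|>0,\qquad\lim\E_x\Big[\|1_SX_{t_0}\|^2+\int_{t_0}^{t_0+2}\|1_Sh_t\|^2dt\Big]\le\varepsilon .
\end{equation}

If $\max_iu_i^2/N\to0$, then for each $n$ there are $n$ disjoint sets of $o(N)$ sites with $\|1_Su\|^2\to1/n$. For $t_0=0$ the expectations in \eqref{cheap} add up to at most $M^2+18g^2$. So one of these sets will do when $n$ is large.

Otherwise take $S=\{i\}$ with $\lim u_i^2/N>0$. Then $\|1_Sh_t\|=|\langle y,\phi(X_t)\rangle|$, where $y=(\sqrt NJ_{ij})_j$ has bounded norm. By Proposition \ref{cesaro}, the limit of this quantity has vanishing time average. By \eqref{mild} the same holds for $\|1_SX_t\|$. So a suitable $t_0$ exists.

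Now modify the drift at the sites $i\in S$ during $[t_0,t_0+2]$ so that
\[
X^i_t=(1+t_0-t)_+X^i_{t_0}+\sigma\int_{t_0}^te^{-(t-s)}dW^i_s .
\]
The added drift is at most $|h^i_t|+|X^i_{t_0}|$ in absolute value. Since $\phi$ is bounded and $|S|=o(N)$, Gronwall's lemma shows that the modification changes $h$ by $o(1)$ in norm. So the modified law has relative entropy at most $(2\varepsilon/\sigma^2+o(1))N$ with respect to $\PP_x$.

Choose $L$ so that each $X^i$, $i\in S$, stays in $[-L,L]$ during $[t_0+1,t_0+2]$ with modified probability at least $3/4$. By Markov's inequality, with probability at least $1/2$ the sites that do so carry half of $\|1_Su\|^2$. In that case
\begin{equation}\label{unsat}
\Big\|\int_0^{t_0+2}e^{-s}D_su\,ds\Big\|\ge\kappa ,
\end{equation}
with $\kappa$ independent of $k$. By \eqref{entineq}, the event \eqref{unsat} has $\PP_x$-probability at least $e^{-\eta N}$ if $\varepsilon$ is small enough.

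We can therefore choose realizations in this event for which $U_t$ is not $(1/k)$-spread at any $t\le k$. Then $U_t$ is singular for all $t$. As $U$ is Lipschitz in time, $A_t=\int_0^tD_sU_s\,ds$ is singular too. In $\HH$,
\[
U_t-u+\int_0^tU_s\,ds=JA_t .
\]
The left side is singular, and the right side is orthogonal to all singular vectors by Lemma \ref{Jfacts}. So both vanish. Thus $U_t=e^{-t}u$, and $A_t=0$ by the same lemma. This contradicts \eqref{unsat}.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm2}}

Let $\ell_t=\log\|U_t\|-\lambda t$, so that $|\dot\ell_t|\le\kappa_1:=1+3g+|\lambda|$. If $\dot\ell_t\ge0$, then $\langle U_t,JD_tU_t\rangle\ge(1+\lambda)\|U_t\|^2$. By Lemma \ref{Jfacts} this implies, for large $N$, that $U_t$ is $c_1$-spread, with $c_1>0$ fixed. Put $t_*=(\log2)/\kappa_1$, and choose $M$ with $e^{-t_*}M+3g+2\sigma\le M$. Call the state $(x,u)$ \emph{good} if $\|x\|\le M$ and $u$ is $c_1$-spread.

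Let $T\ge t_*$ be given by Lemma \ref{growth} for $(c_1,M)$. A \emph{run} starts from a good state and ends when $\ell$ has increased by $\log2$, or after time $T$. It lasts at least $t_*$. It \emph{succeeds} if the increase occurs and the final state is good. At the first time of such an increase we have $\dot\ell\ge0$. So by Lemma \ref{growth}, \eqref{mild} and \eqref{OU}, a run fails with probability at most $e^{-3\eta N}$, for some $\eta\in(0,1/3)$.

From any state with $\|x\|\le M$, a good state is reached within a fixed time $T'$ with probability at least $e^{-2\eta N}$. Indeed, by Lemma \ref{escape} and \eqref{OU}, with probability at least $e^{-\eta N}/2$ we reach a state with $U$ $c$-spread and $\|X\|\le2M$. From there, Lemma \ref{growth} for $(c,2M)$ gives an increase of $\ell$ by $\log2$ with probability at least $1/2$. By \eqref{mild}, the resulting state is good outside the event in \eqref{OU}. An \emph{attempt} starts from a state with $\|x\|\le M$ and ends at the first good state, or after time $T'$.

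Partition the time axis as follows. After a successful run or attempt, start a run. At time $0$ and after any failure, wait until $\|X\|\le M$ and start an attempt. By the strong Markov property and the strong law for martingales, the long run number of failed runs per unit time is at most $e^{-3\eta N}/t_*$. The number of successful attempts exceeds the number of failed runs by at most one. Hence the long run number of attempts per unit time is at most $e^{-\eta N}/t_*$. The fraction of time spent waiting is at most $\pi_N(\|x\|>M)$. Since $\ell$ increases over every successful run,
\[
\lambda_N-\lambda\ge\liminf_{t\to\infty}\frac{\ell_t}t\ge-\kappa_1\Big(\frac{T+T'}{t_*}e^{-\eta N}+\pi_N(\|x\|>M)\Big).
\]
Let $N\to\infty$ and then $\lambda\uparrow\Lambda$. \qed

\section{Proof of Theorem \ref{thm3}}\label{s7}

Let $\Delta\in\cD$ and $a(t)=\Delta(t,t)$. Use \eqref{mehler} with $x=0$ and $\Gamma=\Delta$, and write $B=B(\Delta)$ and $V=V_\Delta=\sum_nnA_n\Delta^{n-1}$. By Lemma \ref{lin},
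\begin{equation}\label{Delta}
\Delta=\sigma^2\int K^B_s\,ds\ge a(r)K^B_r\quad\text{for every }r.
\end{equation}
For $\alpha>0$ let $\varrho_\alpha(T)=e^{-2T}\sum_n(\alpha T)^{2n}/(n!)^2$. This is $R(0,T)$ for the constant kernel $\alpha^2$, and $(2T)^{-1}\log\varrho_\alpha(T)\to\alpha-1$.

\subsection{Proof of part $(a)$}

Let $g\ge g_1>1$ and $\sigma\le g$, so that $\sigma^2/2\le a\le2g^2$. By Theorem \ref{thm2} it suffices to bound $\Lambda$ from below.

We first show that $a\ge a_0g^2$, with $a_0>0$ depending only on $g_1$. We have $A_1(t,t')=g^2\phi'_{a(t)}(0)\phi'_{a(t')}(0)$. The quantity $\phi'_a(0)$ decreases in $a$, and $g\phi'_{\varepsilon g^2}(0)$ increases in $g$. So there are $\alpha>1$ and $\varepsilon>0$, depending only on $g_1$, such that $A_1\ge\alpha^2$ whenever both variances are at most $\varepsilon g^2$.

The logistic law is a scale mixture of centered normal laws \cite{AM}. Thus $\tanh z=\E\operatorname{sign}(z+\tau\zeta)$, with $\zeta$ standard normal and $\tau>0$ independent of it. With $\tau'$ an independent copy of $\tau$, this gives
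\begin{equation}\label{arcsin}
F_{t,t'}(c)=\frac{2g^2}\pi\,\E\arcsin\frac c{\sqrt{(a(t)+\tau^2)(a(t')+\tau'^2)}} .
\end{equation}
Hence $A_n\ge0$ pointwise for every $n$. As $\Delta\ge0$, we get $V\ge B\ge A_1$.

Choose $T$ with $\varrho_\alpha(T)\ge2$, and put $a_0=\varepsilon e^{-2T}$. By \eqref{Delta}, $a(t)\ge a(r)R^B(r,t)\ge a(r)e^{-2(t-r)}$. If $a(t)\le a_0g^2$, then $a\le\varepsilon g^2$ on $[t-T,t]$, and therefore $a(t-T)\le a(t)/2$. Iterating contradicts $a\ge\sigma^2/2$. So $a\ge a_0g^2$.

Next, \eqref{arcsin} gives $A_3\ge\kappa g^{-4}$, and \eqref{Delta} gives $\Delta(t,t')\ge e^{-1}a_0g^2$ for $|t-t'|\le1$. Hence, with $\beta>0$ depending only on $g_1$,
\begin{equation}\label{gap}
V-B\ge2A_3\Delta^2\ge\beta\,1_{\{|t-t'|\le1\}} .
\end{equation}

We also have, for every $t$ and $L>0$,
\begin{equation}\label{green}
\int_{t-L}^tR^B(r,t)\,dr\ge\min\Big\{\frac{a_0g^2}{2\sigma^2},\ \kappa_2\log(1+L)\Big\},
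\end{equation}
with $\kappa_2$ independent of $\sigma$ and $\Delta$. Indeed, if the integral is smaller than the first term, then \eqref{haag} gives $R^B(s,t)\ge\kappa_2/(1+t-s)$ for $s\in[t-L,t]$. Choose $c\le1$ depending only on $g_1$, and then $L\ge1$ independent of $\sigma$, so that the right side of \eqref{green} is at least $4e^2/\beta$ whenever $\sigma\le cg$.

Expanding $\cT_V$ around $\cT_B$ gives
\[
K^V_s=K^B_s+\sum_{n\ge0}\cT_B^n\,\cG\big((V-B)K^V_s\big).
\]
For $r'\ge s$ and $r'\in[r-1,r-\frac12]$ we have $e_{r'}\ge e^{-1}e_r$, and $K^V_s(r,r')\ge e^{-1}R^V(s,r')$ by Lemma \ref{lin}$(a)$. Keep only these pairs $(r,r')$ in the integral defining $\cG$. By \eqref{gap} and \eqref{green}, for $t\ge s+L+1$,
\[
R^V(s,t)\ge\frac\beta{e^2}\int_{t-L}^tR^B(r,t)\int_{r-1}^{r-1/2}R^V(s,r')\,dr'\,dr\ge2\min_{r'\in[t-L-1,\,t-1/2]}R^V(s,r').
\]
By induction in steps of $1/2$, we get $R^V(s,t)\ge\frac12e^{-2(L+1)}\,2^{(t-s)/(L+1)}$ for all $t\ge s$. Hence $\Lambda\ge(\log2)/(2L+2)$ for all $\sigma\le cg$. \qed

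\subsection{Proof of part $(b)$}

For $g<1$, \eqref{Delta} and Lemma \ref{lin}$(a)$ give $a\le\sigma^2/(2-2g)$. Since $1-\phi'(z)\le z^2$, the kernels $V_\Delta$ tend to $g^2$ uniformly as $\sigma\downarrow0$. So $\liminf_{\sigma\downarrow0}\Lambda\ge g-1$, and Theorem \ref{thm2} gives the lower bound.

For the upper bound fix $T$, and let $z_i=\int_0^T(1-\phi'(X^i_t))dt$. By Theorem \ref{thm1},
\begin{equation}\label{zsmall}
\limsup_N\E_{\pi_N}\langle1,z\rangle\le T\sigma^2/(2-2g).
\end{equation}
Suppose that $\langle1,z\rangle\le\delta^2$, and let $\Pi$ be the projection onto the at most $\delta N$ sites with $z_i>\delta$. Let $S_t=e^{t(J-I)}$ and $\|u\|=1$. Below, $o(1)$ refers to $N\to\infty$ followed by $\delta\to0$, uniformly in $u$ and $t\le T$.

By \eqref{tangent}, $N^{-1}\sum_i\sup_{t\le T}|U^i_t|^2$ is bounded. Hence $\int_0^T\|(I-\Pi)(I-D_t)U_t\|^2dt=O(\delta)$, and Duhamel's formula gives
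\[
U_t=S_tu-\int_0^tS_{t-s}J\,\Pi(I-D_s)\Pi U_s\,ds+o(1).
\]
By Lemma \ref{Jfacts}, $\|\Pi S_tJ\Pi\|=o(1)$ and $\|S_t\|\le(1+gt)e^{(g-1)t}+o(1)$. Applying $\Pi$ to the formula gives $\|\Pi U_t\|\le\|S_t\|+o(1)$. Substituting this back, we obtain $\|M_T\|\le\kappa(1+T)^3e^{(g-1)T}$ for small $\delta$ and large $N$, with $\kappa$ independent of $T$.

In all cases $\|M_T\|\le e^{3gT}$. So \eqref{lyap}, \eqref{zsmall} and Markov's inequality give
\[
\limsup_{\sigma\downarrow0}\limsup_{N\to\infty}\lambda_N\le g-1+T^{-1}\log\big(\kappa(1+T)^3\big).
\]
Let $T\to\infty$. \qed

\appendix
\section{Proof of Lemma \ref{lin}}\label{app}

Explicitly,
\[
\cT_V^n(e_s\otimes e_s)(t,t')=e_s(t)e_s(t')\iint\prod_{j=1}^nV(r_j,r'_j)\,dr\,dr',
\]
where the integrals are over $s<r_1<\dots<r_n<t$ and $s<r'_1<\dots<r'_n<t'$. Keeping only those pairs of sequences that have equally many points before $r$ gives the first inequality in $(a)$. The bounds on $R^V$ follow from $0\le V\le g^2$.

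For $(b)$, iterating the equation gives $\Gamma\succeq\varsigma^2\int K^V_r\,dr$. Fix $s$ and let $P=\Gamma-\varsigma^2\int_s^\infty K_r^V\,dr\succeq0$. Then $P(s,s)=\Gamma(s,s)$ and $P=\cT_VP+\varsigma^2\int_{-\infty}^se_r\otimes e_r\,dr$. So $P$ is the Gram kernel of a curve $p$ in a Hilbert space $H$ such that
\[
p_t=e_s(t)p_s+\int_s^te_r(t)G_r\,dr,\qquad t\ge s,
\]
where $G$ has Gram kernel $VP$.

Let $d$ be a curve in a Hilbert space $H'$ with Gram kernel $V$. The map $d_r\otimes p_r\mapsto G_r$ preserves inner products, so it extends to a contraction $\iota:H'\otimes H\to H$. Substitute $G_r=\iota(d_r\otimes p_r)$ and iterate. The $n$-th term of the resulting series for $p_t$ is the image under a contraction of
\[
e_s(t)\Big(\int_{s<r_1<\dots<r_n<t}d_{r_n}\otimes\dots\otimes d_{r_1}\,dr\Big)\otimes p_s .
\]
Its norm is at most $\rho_n\|p_s\|$, where $\rho_n^2=\cT_V^n(e_s\otimes e_s)(t,t)$. We have $\rho_n\le\rho_0(g(t-s))^n/n!$, so the terms with $n\ge2eg(t-s)$ add up to at most $2\rho_0$. Applying the Cauchy--Schwarz inequality to the others gives $(\sum_n\rho_n)^2\le\kappa(1+t-s)R^V(s,t)$. This comparison of norms with a polynomial loss is in the spirit of Haagerup's inequality \cite{Ha}, and it proves \eqref{haag}.

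If $\varsigma>0$, then $R^V(s,t)$ is integrable in $s$. So the last term in \eqref{haag} tends to $0$ along some sequence $s\to-\infty$. The kernel $\Gamma-\varsigma^2\int K_r^V\,dr\succeq0$ therefore vanishes on the diagonal, and hence everywhere. \qed

\end{document}
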